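\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,geometry,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Vv}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
\newcommand{\sH}{\mathsf H}
\newcommand{\Wass}{\mathsf W}
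\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Damped waves driven by one Brownian motion]{A Lipschitz spectral gap and energy-critical mixing for three-dimensional damped wave equations driven by one Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the damped wave equation on $\T^3$ with nonlinearity $u^3$ or $u^5$ and finite rank Brownian forcing, under a saturation condition that a single Brownian motion can satisfy. For the cubic equation we prove a weighted Wasserstein spectral gap whose cost is Lipschitz in the energy norm. The gap of Liu and Lu concerns a small power of a negative Sobolev distance and requires several Brownian motions. For the energy-critical quintic equation we prove unique ergodicity and stretched exponential mixing in the energy norm.

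The Lipschitz gap rests on a bound for the linearized cubic flow that is subexponential in the energy. The weaker condition on the noise is possible because the stable--compact coupling is applied only near smooth states, where Lie brackets involving the Laplacian are available.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A damped medium that is stirred at random through a few large scale modes is expected to forget its initial state, although the forcing reaches the small scales only through the nonlinearity. For the two-dimensional Navier--Stokes equations this was proved by Hairer and Mattingly \cite{HM06,HM08}, who obtained a spectral gap on weighted Lipschitz observables. Wave equations have no smoothing, and their theory is much more recent.

On $\T^3=(\R/2\pi\mathbb Z)^3$ we consider
\begin{align}\label{eq:spde}
 \dd u=v\,\dd t,\qquad \dd v=(\Delta u-a(x)v-u^p)\,\dd t+\sum_{j=1}^mb_j\,\dd W^j_t,\qquad p\in\{3,5\}.
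\end{align}
These are all the odd powers up to the energy-critical one. Liu and Lu \cite{LL} treated $p=3$. They assume that the odd polynomials in $b_1,\dots,b_m$ are dense in $H^1$, which can be arranged with four profiles but never with one. They prove a spectral gap for a weighted cost that behaves like a small power of the distance in $H^{-s}\times H^{-1-s}$, and deduce unique ergodicity and exponential mixing. As observed in \cite{LinLL}, this gives only a H\"older modulus, where the parabolic theory gives a Lipschitz one.

Our first result, Theorem~\ref{thm:gap}, is a spectral gap for $p=3$ in the energy norm and with exponent one. Our second, Theorem~\ref{thm:mix}, gives unique ergodicity and mixing for both powers, at a stretched exponential rate when $p=5$. Both hold under a weaker saturation condition. It is satisfied, for every damping, by a single Brownian motion with an explicit profile. For trigonometric polynomial coefficients it fails only when the solution issued from zero is confined to a proper subspace (Proposition~\ref{prop:noise}).

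The obstacle to a Lipschitz gap is the growth of the linearized flow. At energy $M$, Gronwall's inequality bounds it by $\e^{CM}$. The energy has only an exponential tail, so this yields only small moments. We improve the bound to $\e^{CM/\log M}$. By finite speed of propagation, only the potential energy near a single Lipschitz curve matters, and the Morawetz inequality averaged along that curve shows that this energy is small. For $p=5$ the growth is governed by a Strichartz norm. Tao \cite{Tao} bounded this norm exponentially in the energy and suggested that a polynomial bound should hold. We need, and prove, such a bound for the forced equation. Finally, we show that trajectories spend most of their time near smooth states. H\"ormander's condition is therefore needed only along smooth solutions, where all brackets make sense.

We next discuss earlier work. Martirosyan \cite{Mar} proved exponential mixing for subcubic growth and nondegenerate noise, and \cite{LWXZZ} treats the cubic equation with bounded localized noise. For $p=5$, well-posedness with random or measure-valued forcing is studied in \cite{BLL,SZ}; we know of no published uniqueness theorem for invariant measures. The compensation of a compact defect by finitely many noise directions is taken from \cite{LL}; see also \cite{KNS}. The renewal scheme is that of \cite{Hai,KS}. It was combined with moment bounds on the logarithm of the amplification in \cite{LLS}, for the Schr\"odinger equation. We also use Ball's energy method \cite{Ball}, a splitting of the potential into small and bounded parts in the spirit of \cite{Zel}, and the quadratic variation argument of \cite{MP}. The deterministic estimates build on \cite{Mor,MS,Nak} and on induction on the energy \cite{Bou,Tao}.

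We do not obtain an exponential rate for $p=5$, and our exponent in that case is not explicit. We also do not determine the support of the invariant measure under the weaker saturation condition.

\section{Settings and main results}

Throughout, $a,b_1,\dots,b_m\in C^\infty(\T^3;\R)$, $a\ge a_0>0$, and $B\xi=\sum_j\xi_jb_j$. Put $\Hh^k=H^{k+1}\times H^k$ and $\Hh^\infty=\bigcap_k\Hh^k$. The phase space is $\Hh=\Hh^0$, with norm $\norm\cdot$. Solutions $X=(u,v)$ are continuous in $\Hh$ and have $u\in L^4_{\rm loc}L^{12}$. They exist globally (Appendix~\ref{app:est}) and define a Feller semigroup $P_t$.

With $\eta=\min\{1,a_0/4\}$, we use the modified energy of \cite{LL} and its dissipation,
\begin{align*}
 \Vv(u,v)&=1+\int\Big(\frac{v^2+|\nabla u|^2}2+\frac{u^{p+1}}{p+1}+\eta uv+\frac\eta2au^2\Big),\\
 \mathsf V(u,v)&=\int\big((a-\eta)v^2+\eta|\nabla u|^2+\eta u^{p+1}\big).
\end{align*}
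The inequalities of Young and H\"older give
\begin{align}\label{eq:coercive}
 \Vv-1\asymp\norm{(u,v)}^2+\int u^{p+1},\qquad \Vv-1\le C\big(\mathsf V+\mathsf V^{2/(p+1)}\big).
\end{align}

\subsection{Saturation}

\begin{definition}
Let $\cS$ be the smallest linear subspace of $C^\infty(\T^3)$ that contains $b_1,\dots,b_m$ and is stable under $\Delta$, under multiplication by $a$, and under products of $p$ elements. The forcing is \emph{saturating} if $\cS$ is dense in $L^2(\T^3)$.
\end{definition}

\subsection{Main results}
For $\lambda>0$ define the cost
\begin{align*}
 d_\lambda(\sx,\sy)=\norm{\sx-\sy}\,\e^{\lambda(\Vv(\sx)+\Vv(\sy))}.
\end{align*}
Let $\Wass_\lambda(\mu_1,\mu_2)$ be the infimum of $\int d_\lambda$ over all couplings of $\mu_1$ and $\mu_2$. It dominates the $1$-Wasserstein distance of the energy norm.

\begin{theorem}\label{thm:gap}
Let $p=3$ and let the forcing be saturating. There are $T,\lambda_0>0$ such that, for each $0<\lambda\le\lambda_0$, there are $C,\varrho>0$ with
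\begin{align}\label{eq:gap}
 \Wass_\lambda(\mu_1P_t,\mu_2P_t)\le C\e^{-\varrho t}\,\Wass_\lambda(\mu_1,\mu_2),\qquad t\ge T,
\end{align}
for all probability measures $\mu_1,\mu_2$ on $\Hh$.
\end{theorem}

In particular, $P_t$ contracts the seminorm $\sup|\varphi(\sx)-\varphi(\sy)|/d_\lambda(\sx,\sy)$ exponentially.

\begin{theorem}\label{thm:mix}
Let $p\in\{3,5\}$ and let the forcing be saturating. Put $\theta=1$ if $p=3$; if $p=5$, let $\theta\in(0,1)$ be the absolute constant of Lemma~\ref{lem:dep}. Then $P_t$ has a unique invariant probability measure $\mu$, and $\mu(\Hh^\infty)=1$. There is $\lambda_0>0$ such that $\int\e^{2\lambda_0\Vv}\dd\mu<\infty$ and, for each $0<\lambda\le\lambda_0$ and some $C,c>0$,
\begin{align}\label{eq:mix}
 \Wass_\lambda(P_t(\sx,\cdot),\mu)\le C\e^{2\lambda\Vv(\sx)}\e^{-ct^\theta},\qquad \sx\in\Hh,\ t\ge0.
\end{align}
Moreover, the solutions $X,Y$ issued from any $\sx,\sy$ can be coupled so that, for a random time $\mathsf T$,
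\begin{align}\label{eq:path}
 \norm{X_t-Y_t}\le\e^{-ct}\quad(t\ge\mathsf T),\qquad \E\,\e^{c\mathsf T^\theta}\le C\e^{\lambda(\Vv(\sx)+\Vv(\sy))}.
\end{align}
\end{theorem}

\begin{proposition}\label{prop:noise}
Let $p\in\{3,5\}$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If the odd polynomials in $b_1,\dots,b_m$ are dense in $L^2$, the forcing is saturating. This covers the hypothesis of \cite{LL}.
\item For every $a$, the forcing is saturating when $m=1$ and $b_1$ is any nonzero multiple of
\[
 1+\cos x_1+\cos(x_1+x_2)+\cos(x_1+x_2+x_3)+\sin2x_1 .
\]
\item If $a$ and the $b_j$ are trigonometric polynomials, the forcing fails to be saturating if and only if the solution issued from $0$ stays almost surely in a fixed proper closed subspace of $\Hh$.
\end{enumerate}
\end{proposition}

\section{A criterion for a Lipschitz spectral gap}\label{sec:criterion}

In this section $\Hh$ is any separable Hilbert space and $P_t$ is a Feller semigroup on it. Fix $T>0$ and $\theta\in(0,1]$. Let $E=C_0([0,T];\R^m)$ carry Wiener measure $\gamma$, with Cameron--Martin space $H_T$. We suppose that $P_t(\sx,\cdot)$ is the law of $\Phi_t(\sx,\cdot)$ for $t\le T$, where $(\sx,\omega)\mapsto(\Phi_t(\sx,\omega))_{t\le T}$ is continuous from $\Hh\times E$ to $C([0,T];\Hh)$.

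A \emph{trajectory} is a path satisfying $X_{kT+t}=\Phi_t(X_{kT},\omega_k)$ for some drivers $\omega_k\in E$. Independent Wiener drivers give the Markov process. A subscript $k$ on a function of $(\sx,\omega)$ means evaluation at $(X_{kT},\omega_k)$.

Let $\Vv\ge1$ be continuous and bounded on bounded sets, with $\norm\sx^2\le C\Vv(\sx)$. The size of a block is
\begin{align*}
 \sH(\sx,\omega)=\sup_{t\le T}\Vv(\Phi_t(\sx,\omega))+\norm\omega_{C^{1/4}}^2 .
\end{align*}

The first two assumptions control the energy and the amplification.

\begin{assumption}\label{as:lyap}
There are $\kappa>0$ with $\e^{-\kappa T}\le1/16$ and a Borel function $Z\ge0$ such that, for all $\sx$, $\omega$, $t\le T$ and $r\ge0$,
\[
 \Vv(\Phi_t(\sx,\omega))+\norm\omega^2_{C^{1/4}}\le\e^{-\kappa t}\Vv(\sx)+Z(\sx,\omega),\qquad \gamma\{Z(\sx,\cdot)>r\}\le C\e^{-cr}.
\]
\end{assumption}

\begin{assumption}\label{as:amp}
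There are continuous functions $\Xi\ge1$, $J\in\mathcal L(\Hh)$ and $\cA\in\mathcal L(H_T,\Hh)$ of $(\sx,\omega)$ with the following properties. For each $\eps>0$ there is $L$ with $\Xi\le L+\eps\sH^{1/\theta}$. If $\delta=\norm\xi+\norm h_{H_T}\le\e^{-\Xi}$, then
\begin{align*}
 \sup_{t\le T}\norm{\Phi_t(\sx+\xi,\omega+h)-\Phi_t(\sx,\omega)}&\le\e^{\Xi-1}\delta,\\
 \norm{\Phi_T(\sx+\xi,\omega+h)-\Phi_T(\sx,\omega)-J\xi-\cA h}&\le\e^{\Xi}\delta^2 .
\end{align*}
\end{assumption}

The stable--compact structure and the dense range are required only on a set of regular states.

\begin{assumption}\label{as:comp}
There are $\mathcal R\subset\Hh$ and a Borel set $\Omega_*\subset E$ of full measure such that, on $\mathcal R\times\Omega_*$, the operator $\cA$ has dense range and $J=S+K$ with $\norm S<\e^{-2}$ and $K$ compact.
\end{assumption}

A trajectory on the blocks $-n,\dots,-1$, where $n\le\infty$, is called \emph{$R$-tempered} if $\sum_{i=1}^j\sH_{-i}^{1/\theta}\le Rj$ for every finite $j\le n$.

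\begin{assumption}\label{as:reg}
If $X^n$ are $R$-tempered trajectories whose lengths tend to infinity, then a subsequence of $X^n_0$ converges to a point of $\mathcal R$.
\end{assumption}

\begin{assumption}\label{as:acc}
For all $R,r>0$ there are $n\ge1$ and a set of drivers $(\omega_0,\dots,\omega_{n-1})$ of positive measure, each of which sends all of $\{\Vv\le R\}$ into the ball $B(0,r)$ at time $nT$.
\end{assumption}

\begin{theorem}\label{thm:criterion}
Under Assumptions \ref{as:lyap}--\ref{as:acc} there are a unique invariant probability measure $\mu$ and $\lambda_0>0$ with $\int\e^{2\lambda_0\Vv}\dd\mu<\infty$ such that \eqref{eq:mix} and \eqref{eq:path} hold. If $\theta=1$, then \eqref{eq:gap} holds as well.
\end{theorem}

The proof occupies the rest of this section. By Assumption~\ref{as:lyap}, for $nT\le t\le(n+1)T$,
\[
 \Vv(X_t)\le\e^{-\kappa t}\Vv(X_0)+Z_n+\sum_{j<n}16^{j+1-n}Z_j .
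\]
Hence there is $\lambda_0>0$ such that
\begin{align}
 \E\,\e^{\lambda\Vv(X_t)}&\le C\exp\{\lambda\e^{-\kappa t}\Vv(X_0)\},\qquad 0<\lambda\le8\lambda_0,\label{eq:mom}\\
 \sum_{k<n}\sH_k^{1/\theta}&\le C\Vv(X_0)^{1/\theta}+C\sum_{k<n}Z_k^{1/\theta}.\label{eq:sumH}
\end{align}

\subsection{Compensation on most blocks}
Call an open ball $O\subset\Hh\times E$ \emph{admissible} if, on the concentric ball $2O$, the function $\Xi$ is bounded and $\norm{J+\cA Q}\le\e^{-2}$ for one finite rank operator $Q:\Hh\to H_T$.

\begin{lemma}\label{lem:bad}
For each $\eps>0$ there are admissible balls $O_1,\dots,O_N$ with the following property. Let $\chi$ be the indicator of the complement of their union, and put
\[
 G=\sup_{n\ge0}\Big(\sum_{k<n}\chi_k\Xi_k-\frac n2\Big).
\]
Then the process issued from any $\sx$ satisfies $\Prob\{G>\eps\Vv(\sx)^{1/\theta}+s\}\le C\e^{-cs^\theta}$ for $s\ge0$. If $\theta=1$, one may take $c=4$.
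\end{lemma}

\begin{proof}
At a point of $\mathcal R\times\Omega_*$, approximate $-K$ by a finite rank operator with values in the range of $\cA$. By continuity, the point is the centre of an admissible ball. Countably many such balls $O_1,O_2,\dots$ cover $\mathcal R\times\Omega_*$.

Let $\eps_1>0$ be small and take $L\ge1$ with $\Xi\le L+\eps_1\sH^{1/\theta}$. Put $R=L/\eps_1$ and choose a compact $\mathcal K\subset\Omega_*$ with $\gamma(\mathcal K^c)\le\eps_1\e^{-8L}$. There is $N$ such that $(X_0,\omega)\in O_1\cup\dots\cup O_N$ whenever $\omega\in\mathcal K$ and $X$ is $R$-tempered with at least $N$ blocks. Otherwise Assumption~\ref{as:reg} would give a limit point in $\mathcal R\times\Omega_*$ that lies in no $O_i$.

We use an elementary covering fact. If $a_i\ge0$, then
\begin{align}\label{eq:cover}
 \#\{k\le n:\ a_{k-j}+\dots+a_{k-1}>Rj\text{ for some }1\le j\le k\}\le R^{-1}\sum_{0\le i<n}a_i .
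\end{align}
To see this, take the largest such $k$ with a corresponding $j$, discard $k-j+1,\dots,k$, and repeat; the windows obtained are disjoint. Consequently
\[
 \sum_{k<n}\chi_k\le N+\sum_{k<n}\big(\one_{\omega_k\notin\mathcal K}+R^{-1}\sH_k^{1/\theta}\big).
\]
Since $\chi\Xi\le L\chi+\eps_1\sH^{1/\theta}$, estimate \eqref{eq:sumH} gives
\[
 G\le LN+C\eps_1\Vv(\sx)^{1/\theta}+\sup_n\sum_{k<n}\zeta_k,\qquad \zeta_k=L\one_{\omega_k\notin\mathcal K}+C\eps_1Z_k^{1/\theta}-\tfrac12,
\]
with $C$ independent of $\eps_1$. For small $\eps_1$ the conditional mean of $\zeta_k$ given the past is at most $-1/4$, and Lemma~\ref{lem:tail} applies. If $\theta=1$ and $\eps_1$ is small, Cauchy--Schwarz shows that the conditional mean of $\e^{4\zeta_k}$ is at most one. The maximal inequality for supermartingales then gives $c=4$.
\end{proof}

\subsection{Coupling on one block}

\begin{lemma}\label{lem:block}
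Fix the balls of Lemma~\ref{lem:bad}. There are $r_*\in(0,1]$ and $C$ such that each pair $\sx,\sy$ admits a coupling $(\omega,\omega')$ of $\gamma$ with itself, measurable in the pair, and an event $\mathcal M$ with the following properties. Here $r=\norm{\sx-\sy}$, and $\chi,\Xi$ are evaluated at $(\sx,\omega)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item On $\mathcal M\cap\{r\e^{\chi\Xi}\le r_*\}$, the distance $\norm{\Phi_t(\sy,\omega')-\Phi_t(\sx,\omega)}$ is at most $C\e^{\chi\Xi}r$ for $t\le T$, and at most $\e^{\chi\Xi-1}r$ for $t=T$.
\item $\E\,\one_{\mathcal M^c}(F(\omega)+F'(\omega'))\le Cr(\norm F_{L^2(\gamma)}+\norm{F'}_{L^2(\gamma)})$ for all $F,F'\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $r>r_*$, take $\omega'=\omega$ and let $\mathcal M$ be the whole space. Otherwise let $\psi_0,\dots,\psi_N$ be a Lipschitz partition of unity on $\Hh\times E$, with $\psi_0=0$ on $\bigcup O_i$ and $\psi_i=0$ outside $2O_i$ for $i\ge1$. We suppress the argument $\sx$. Put $h_0=0$ and $h_i=Q_i(\sy-\sx)$, where $Q_i$ is the operator attached to $O_i$. Let $\rho_h=\exp(-\int\dot h\,\dd\omega-\frac12\norm h_{H_T}^2)$, so that the shift by $h$ sends $\rho_h\gamma$ to $\gamma$.

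Give the pair $(\omega,\omega+h_i)$ the mass
\[
 \min\{\psi_i(\omega),\ \psi_i(\omega+h_i)\rho_{h_i}(\omega)\}\,\gamma(\dd\omega),
\]
and sum over $i$. This defines the coupling on $\mathcal M$. Both marginals are dominated by $\gamma$. Since the $\psi_i$ are Lipschitz and $\norm{\rho_{\pm h_i}-1}_{L^2(\gamma)}\le Cr$, both remainders have densities of norm at most $Cr$ in $L^2(\gamma)$. Complete the coupling by the normalized product of the remainders. This proves (ii).

If $i=0$ is used, then $\chi=1$ and (i) follows from Assumption~\ref{as:amp}. If $i\ge1$ is used, then $\Xi$ is bounded. For small $r_*$ the same assumption bounds the distance by $Cr$, and the final distance by $\e^{-2}r+Cr^2\le\e^{-1}r$.
\end{proof}

\subsection{Proof of the criterion}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
An \emph{attempt} from $(\sx,\sy)$ applies Lemma~\ref{lem:block} block after block. Let $r_n$ be the distance at time $nT$, and write $r=\norm{\sx-\sy}$. Let $\sigma\le\infty$ be the first block in which the event in (i) does not occur. For finite $n\le\sigma$,
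\begin{align}\label{eq:attempt}
 r_n\e^{\chi_n\Xi_n}\le r\exp\Big(-n+\sum_{k\le n}\chi_k\Xi_k\Big)\le2r\e^{G-n/2}.
\end{align}
In all the couplings below both components are copies of the Markov process, so \eqref{eq:mom} applies to each of them. The variable $G$ is computed along $X$.

\medskip\noindent\emph{Step 1. Renewal.}
Take $\eps=1$ in Lemma~\ref{lem:bad}. Suppose $\sx,\sy\in B_0=B(0,\delta_0/2)$, where $\delta_0\le1$, and put $s_n=\log(1/\delta_0)+n/2$. If $G\le s_n/2+\log(r_*/2)$, the left side of \eqref{eq:attempt} is at most $r_*\e^{-s_n/2}$. The block $n$ can then fail only through $\mathcal M^c$. By Lemmas~\ref{lem:bad} and~\ref{lem:block}(ii),
\[
 \Prob\{\sigma=n\}\le C\e^{-cs_n^\theta},
\]
with constants independent of $\delta_0$. Fix $\delta_0$ so that $\Prob\{\sigma<\infty\}\le1/4$.

Let $\tau$ be the number of blocks that two solutions with the same drivers need to enter $B_0\times B_0$. Put $\mathbb V=\e^{\lambda_0\Vv(\sx)}+\e^{\lambda_0\Vv(\sy)}$. By \eqref{eq:mom}, after any number $n\ge1$ of blocks the mean of $\mathbb V$ is at most $\mathbb V/2+C_1$. Assumption~\ref{as:acc} gives $n$ and $q>0$ such that, from $\{\mathbb V\le4C_1\}$, the pair is in $B_0\times B_0$ after $n$ blocks with probability at least $q$. For the process killed on $B_0\times B_0$, the mean of $1+q\mathbb V/(6C_1)$ therefore contracts by a fixed factor every $n$ blocks. Thus $\E\,\e^{c\tau}\le C\mathbb V$.

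Now use equal drivers until the pair enters $B_0\times B_0$, make an attempt, and start again whenever an attempt fails. Let $\Lambda$ be the number of blocks between the start of an attempt and the start of the next one. The two preceding bounds, \eqref{eq:mom} and Cauchy--Schwarz give $\E\,\one_{\sigma<\infty}\e^{c\Lambda^\theta}\le C$. By H\"older's inequality, this mean is at most $1/2$ after decreasing $c$. Since $s\mapsto s^\theta$ is subadditive, the strong Markov property shows that some attempt never fails, and that its starting block $\ell$ satisfies $\E\,\e^{c\ell^\theta}\le C\mathbb V$.

For $n\ge\ell$ and $nT\le t\le(n+1)T$ we have $\norm{X_t-Y_t}\le C\e^{G+\ell-n/2}$, with $G$ computed from time zero. Hence \eqref{eq:path} holds with $\mathsf T=C(1+G+\ell)$. By Jensen's inequality, decreasing $c$ gives any prescribed $\lambda$. Cauchy--Schwarz and \eqref{eq:mom} now yield
\begin{align}\label{eq:global}
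 \E\,d_\lambda(X_t,Y_t)\le C\e^{-ct^\theta}\e^{2\lambda(\Vv(\sx)+\Vv(\sy))},\qquad t\ge0 .
\end{align}
By \eqref{eq:global} and \eqref{eq:mom}, $P_t(\sx,\cdot)$ is Cauchy in the $1$-Wasserstein distance as $t\to\infty$. Its limit $\mu$ is invariant by the Feller property, and has the stated moment by Fatou's lemma. Uniqueness follows from \eqref{eq:path}, and \eqref{eq:mix} follows from \eqref{eq:global}.

\medskip\noindent\emph{Step 2. The Lipschitz gap.}
Let $\theta=1$ and take $\eps=\lambda/2$ in Lemma~\ref{lem:bad}, so that $\norm{\e^G}_{L^2}\le C\e^{\lambda\Vv(\sx)/2}$. Fix $t\in[nT,(n+1)T)$ with $n\ge1$. Make one attempt from $(\sx,\sy)$, and after a failure continue with the coupling of Step~1. For $k\le n$ put
\[
 t_k=\min\{t,(k+1)T\},\qquad F_k=\e^{4\lambda\Vv(X_{t_k})}+\e^{4\lambda\Vv(Y_{t_k})}.
\]
Since $t_k\ge T$, \eqref{eq:mom} gives $\norm{F_k}_{L^2}\le C\e^{\lambda(\Vv(\sx)+\Vv(\sy))/4}$.

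On $\{\sigma>n\}$ we have $d_\lambda(X_t,Y_t)\le Cr\e^{G-n/2}F_n$. On $\{\sigma=k\}$ with $k\le n$, the conditional mean of $d_\lambda(X_t,Y_t)$ is at most $C\e^{-c(t-t_k)}F_k$ by \eqref{eq:global}. Moreover
\[
 \E\,\one_{\sigma=k}F_k\le Cr\e^{-k/2}\norm{\e^G}_{L^2}\norm{F_k}_{L^2}.
\]
Indeed, if block $k$ fails because $r_k\e^{\chi_k\Xi_k}>r_*$, then $1\le2r\e^{G-k/2}/r_*$ by \eqref{eq:attempt}. If it fails through $\mathcal M^c$, apply Lemma~\ref{lem:block}(ii) conditionally on the past, and then \eqref{eq:attempt} and Cauchy--Schwarz.

Summing over $k$ gives $\E\,d_\lambda(X_t,Y_t)\le C\e^{-\varrho t}d_\lambda(\sx,\sy)$. Integration against a coupling of $\mu_1$ and $\mu_2$ proves \eqref{eq:gap}.
\end{proof}

\section{Spectral gap and mixing of the wave equation}

We verify the assumptions with $\mathcal R=\Hh^\infty$. Let $S(t)$ be the semigroup generated by $\mathbb A(u,v)=(v,\Delta u-u-av)$. The usual modified energy shows that it decays like $\e^{-\varpi t}$ on $\Hh$, hence also on $\Hh^k=\operatorname{Dom}\mathbb A^k$. Fix $T\ge1$ with $\norm{S(T)}<\e^{-2}$ and $\e^{-\kappa T}\le1/16$, where $\kappa$ comes from Lemma~\ref{lem:lyap}.

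For a continuous driver $W$, put $\bar X=(u,\bar v)=(u,v-BW)$. Equation \eqref{eq:spde} becomes
\begin{align}\label{eq:shift}
 \partial_t\bar X=\mathbb A\bar X+(BW,\ u-u^p-aBW),
\end{align}
which defines $\Phi_t$. Since $u^p\in L^1_{\rm loc}L^2$, solutions satisfy
\begin{align}\label{eq:energy}
 \frac{\dd}{\dd t}\Vv(\bar X)=-\mathsf V(\bar X)+\mathsf L,\qquad \mathsf L=\ip{-\Delta u+u^p+(\eta-a)\bar v}{BW}.
\end{align}

\subsection{Asymptotic regularity}
The next two lemmas verify Assumption~\ref{as:reg}. In their proofs $W$ is the concatenated driver, normalized by $W(0)=0$. Along an $R$-tempered trajectory, $\Vv(X_t)$ and $|W(t)|$ are bounded by a polynomial in $|t|$ that depends only on $R$.

\begin{lemma}\label{lem:compact}
Let $X^n$ be $R$-tempered trajectories whose lengths are infinite or tend to infinity. Along a subsequence, the drivers converge uniformly on each block, and the states at block times converge in $\Hh$, to those of an $R$-tempered trajectory $X$ on $(-\infty,0]$.
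\end{lemma}

\begin{proof}
Extract a diagonal subsequence along which the drivers converge uniformly and the states at block times converge weakly in $\Hh$, hence strongly in $\Hh^{-1}$. By \eqref{eq:weak}, $X^n_t$ converges weakly for every $t$ to $X_t$, where $X$ is a trajectory. It is $R$-tempered by lower semicontinuity.

For small $\kappa'>0$, the functional $\mathsf V-\kappa'\Vv$ is weakly lower semicontinuous. The term $\mathsf L$ passes to the limit because $p<6$. By \eqref{eq:energy},
\[
 \Vv(X^n_0)=\e^{-\kappa's}\Vv(\bar X^n_{-s})+\int_{-s}^0\e^{\kappa't}\big[(\kappa'\Vv-\mathsf V)(\bar X^n_t)+\mathsf L^n_t\big]\dd t,
\]
and the same identity holds for $X$. Fatou's lemma, followed by $s\to\infty$, gives $\limsup\Vv(X_0^n)\le\Vv(X_0)$. Each term of $\Vv$ is weakly lower semicontinuous, so each converges, and $X^n_0\to X_0$ strongly. The same argument applies at every block time.
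\end{proof}

\begin{lemma}\label{lem:smooth}
An $R$-tempered trajectory on $(-\infty,0]$ has $X_0\in\Hh^\infty$. Also, a solution issued from $\Hh^\infty$ is continuous with values in $\Hh^\infty$, for every driver.
\end{lemma}

\begin{proof}
\emph{Step 1. The large values of $u$.}
Put $m_K(t)=\norm{u^{p-1}\one_{|u|>K}}_{L^3}$. We claim that, for each $\eps>0$, there is a polynomially bounded function $K(t)$ with
\begin{align}\label{eq:ui}
 \int_{s}^0m_{K(t)}(t)\,\dd t\le\eps(1+|s|),\qquad s\le0.
\end{align}
If $p=3$, then $m_K\le K^{-2}\norm u_{L^{12}}^4$. By \eqref{eq:cubicS} it suffices to take $K^2=C\sH_k^6/\eps$ on block $k$.

Let $p=5$ and $R'>2R$. Call a block good if the trajectory up to its end is $R'$-tempered. By Lemmas~\ref{lem:compact} and~\ref{lem:dep}, the restrictions of $u$ to good blocks are precompact in $L^4L^{12}$. So the integral of $m_K$ over good blocks tends to zero uniformly as $K\to\infty$.

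If one of the last $n$ blocks is not good, a window witnessing this has length $j$ with $R'j<R(n+j)$, so $j<n$. By \eqref{eq:cover} there are at most $2Rn/R'$ such blocks. For each $\eps_1>0$, Corollary~\ref{cor:torus} gives $L$ such that the integral of $m_0$ over block $k$ is at most $L+\eps_1\sH_k^{1/\theta}$. The blocks that are not good thus contribute at most $(2L/R'+\eps_1)Rn$. Choosing $\eps_1$, then $R'$, then a constant $K$ proves \eqref{eq:ui}.

\medskip\noindent\emph{Step 2. Difference quotients.}
Let $\delta_hf=(f(\cdot+h)-f)/|h|$ and $D=\delta_h\bar X$. Splitting $u$ and its translate at height $K$ gives
\[
 \norm{\delta_h(u^p)}_{L^2}\le Cm_K\norm D+CK^{p-1}\norm{\nabla u}_{L^2}.
\]
Apply $\delta_h$ to \eqref{eq:shift}. All other source terms, including the commutator with $a$, are polynomially bounded in $\Hh$, uniformly in $h$. Duhamel's formula and Gronwall's inequality give, for $s\le t\le0$,
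\[
 \norm{D_t}\le C\e^{-\varpi(t-s)+C\int_s^tm_K}\norm{D_s}+\int_s^t\e^{-\varpi(t-r)+C\int_r^tm_K}F(r)\,\dd r .
\]
Here $F$ is a polynomial in $|r|$ independent of $h$, and $C$ does not depend on $K$. For small $\eps$, \eqref{eq:ui} shows that the first term vanishes as $s\to-\infty$. Hence $X_t\in\Hh^1$. Since $\eps$ is arbitrary, $\norm{X_t}_{\Hh^1}$ grows subexponentially as $t\to-\infty$.

For $k\ge2$ the space $H^k$ is an algebra. If $\norm u_{H^k}$ grows subexponentially, Duhamel's formula for \eqref{eq:shift} from $-\infty$ converges in $\Hh^k$ and has subexponential growth. Induction gives the first assertion. The same estimates on $[0,T]$, with $K=0$, give the second.
\end{proof}

\subsection{Stable--compact structure and dense Malliavin range}
Let $J_{s,t}$ be the propagator of
\begin{align}\label{eq:lin}
 \partial_t^2w-\Delta w+a\partial_tw+pu^{p-1}w=0,
\end{align}
and put $J=J_{0,T}$ and $\cA h=\int_0^TJ_{s,T}(0,B\dot h(s))\,\dd s$. If $\sx\in\Hh^\infty$, then $u$ is smooth in space. By Duhamel's formula $J-S(T)$ is then bounded from $\Hh$ to $\Hh^1$, hence compact on $\Hh$. The next theorem completes the verification of Assumption~\ref{as:comp}, with $\Omega_*$ from Lemma~\ref{lem:sep}.

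\begin{theorem}\label{thm:dense}
If the forcing is saturating, then $\cA(\sx,\omega)$ has dense range in $\Hh$ for all $\sx\in\Hh^\infty$ and $\omega\in\Omega_*$.
\end{theorem}

\begin{proof}
Let $\zeta_T\in\Hh^*$ annihilate the range, and put $\zeta_t=J_{t,T}^*\zeta_T$. Then $\ip{\zeta_t}{(0,b_j)}=0$ for all $t$ and $j$.

\medskip\noindent\emph{Step 1. Brackets.}
Consider vector fields on $\Hh^\infty$ that are polynomials, with smooth coefficients, in $u,v$ and their spatial derivatives. Write $[Y,Y']=DY'\,Y-DY\,Y'$, and let $F=(v,\Delta u-av-u^p)$ be the drift.

Suppose $\ip{\zeta_t}{Y(X_t)}\equiv0$. The function $P(t,y)=\ip{\zeta_t}{Y(\bar X_t+(0,By))}$ is a polynomial in $y\in\R^m$ with $C^1$ coefficients, and $P(t,\omega(t))\equiv0$. By Lemma~\ref{lem:sep}, $P\equiv0$. At $y=\omega(t)$ we have
\[
 \partial_{y_j}P=\ip{\zeta_t}{[(0,b_j),Y](X_t)},\qquad \partial_tP=\ip{\zeta_t}{[F,Y](X_t)},
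\]
so both vanish. Thus $\ip{\zeta_t}{Y(X_t)}\equiv0$ for all $Y$ in the smallest space $\mathfrak i$ that contains the fields $(0,b_j)$ and is stable under brackets with them and with $F$. By the Jacobi identity, $[\mathfrak i,\mathfrak i]\subset\mathfrak i$.

\medskip\noindent\emph{Step 2. Constant fields in $\mathfrak i$.}
Let $\cS_0=\{\phi\in C^\infty:(0,\phi)\in\mathfrak i\}$. For $\phi\in\cS_0$, the space $\mathfrak i$ contains $I_\phi=[(0,\phi),F]=(\phi,-a\phi)$. Repeated brackets of such fields with $F$ give
\[
 (0,u^{p-k}\phi_1\cdots\phi_k)\in\mathfrak i,\qquad \phi_i\in\cS_0,\quad 2\le k\le p .
\]
So $\cS_0$ is stable under products of $p$ elements. Put $\psi=(\sum_jb_j^2)^{(p-1)/2}$. Both $f=\psi$ and $f=\psi^2$ are sums of products of $p-1$ elements of $\cS_0$. Hence $\mathfrak i$ contains
\[
 N_f=[(0,fu),F]=(fu,-afu-fv).
\]
Let $\phi\in\cS_0$ and $\varphi=\psi\phi\in\cS_0$. Then $[I_\phi,N_\psi]=(\varphi,0)\in\mathfrak i$, and subtracting $I_\varphi$ shows that $a\varphi\in\cS_0$. Next, $\mathfrak i$ contains
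\[
 U=[(\varphi,0),F]=(0,\Delta\varphi-pu^{p-1}\varphi).
\]
Since $[N_f,(0,g(u))]=(0,f(g+u\,\partial_ug))$, we find
\[
 p[N_{\psi^2},U]-[N_\psi,[N_\psi,U]]=(0,(p-1)\psi^2\Delta\varphi).
\]
Thus $\phi\in\cS_0$ implies that $\psi\phi$, $a\psi\phi$ and $\psi^2\Delta(\psi\phi)$ belong to $\cS_0$.

\medskip\noindent\emph{Step 3. Division by $\psi$.}
Let $\cS'$ be the space of smooth $\phi$ with $\psi^k\phi\in\cS_0$ for all large $k$. It contains the $b_j$ and is stable under multiplication by $a$ and under products of $p$ elements. For $\phi\in\cS'$ and large $k$ we have $\psi^2\Delta(\psi^k\phi)=\psi^k\Pi(k)\in\cS_0$, where
\[
 \Pi(k)=\psi^2\Delta\phi+2k\psi\nabla\psi\cdot\nabla\phi+k\psi\phi\Delta\psi+k(k-1)\phi|\nabla\psi|^2 .
\]
So $\Pi(k)\in\cS'$ for large $k$. As $\Pi$ is a polynomial in $k$, also $\Pi(0)\in\cS'$, and hence $\Delta\phi\in\cS'$. Therefore $\cS\subset\cS'$.

The gradient of a smooth function vanishes almost everywhere on its zero set. So every element of $\cS$ vanishes almost everywhere on $\{\psi=0\}$, and saturation forces $\psi>0$ almost everywhere.

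Let $q_t\in L^2$ be the second component of $\zeta_t$ and let $\phi\in\cS$. Then $q_t\perp\psi^k\phi$ for all large $k$. By the Weierstrass theorem, $q_t\perp g(\psi)\phi$ for every continuous $g$ with $g(0)=0$. Dominated convergence gives $q_t\perp\phi$, so $q_t\equiv0$. Differentiating $\ip{\zeta_t}{(0,\phi)}\equiv0$ gives $\ip{\zeta_t}{(\phi,-a\phi)}\equiv0$ for every smooth $\phi$. Hence $\zeta_T=0$.
\end{proof}

\subsection{Characterization of saturation}

\begin{proof}[Proof of Proposition~\ref{prop:noise}]
(a) This is clear for $p=3$. For $p=5$, the space $\cS$ contains the monomials in $b=(b_1,\dots,b_m)$ of degree $1$ modulo $4$. Its closure is stable under multiplication by continuous functions of $|b|^4$. A monomial $\phi$ of degree $3$ modulo $4$ is the $L^2$ limit of $\phi|b|^2/(|b|^2+\eps)$, so it lies in the closure too.

(b) If $\cS$ contains a finite sum of eigenfunctions of $\Delta$ with distinct eigenvalues, it contains each of them. So it contains the five terms of $b_1$, and since $1\in\cS$ it is an algebra. From $2\cos x_1\sin2x_1=\sin x_1+\sin3x_1$ we get $\sin x_1\in\cS$. In the complexification, splitting $\e^{-ix_1}\cos(x_1+x_2)$ into eigenfunctions gives $\e^{ix_2}$. Splitting $\e^{-i(x_1+x_2)}\cos(x_1+x_2+x_3)$ gives $\e^{ix_3}$. Thus $\cS$ contains all trigonometric polynomials.

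(c) Here $\cS$ consists of trigonometric polynomials, so it is spanned by eigenfunctions. Let $\mathcal Y$ be its closure in $L^2$. Then $(\mathcal Y\cap H^1)\times\mathcal Y$ is invariant under $S(t)$. If $u\in\mathcal Y\cap L^{2p}$, then $u^p\in\mathcal Y$, as one sees by approximating $u$ by spectral truncations of $\e^{\eps\Delta}u$. The Picard iteration for \eqref{eq:shift} therefore stays in this subspace, which is proper if the forcing is not saturating.

Conversely, suppose a nonzero functional annihilates $\Phi_T(0,\omega)$ almost surely. By continuity it does so for every $\omega$, so it annihilates the range of $\cA(0,\omega)$. By Theorem~\ref{thm:dense} the forcing is not saturating.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorems~\ref{thm:gap} and~\ref{thm:mix}]
Assumptions~\ref{as:lyap} and~\ref{as:acc} are Lemma~\ref{lem:lyap}. Assumption~\ref{as:amp} is Lemma~\ref{lem:dep}, with $\theta=1$ when $p=3$. Assumptions~\ref{as:comp} and~\ref{as:reg} were verified above. Theorem~\ref{thm:criterion} now gives everything except $\mu(\Hh^\infty)=1$.

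For the two-sided stationary process, $\E\,\sH_0^{1/\theta}<\infty$. By the ergodic theorem, almost every trajectory is $R$-tempered for some $R$, and Lemma~\ref{lem:smooth} applies.
\end{proof}

\appendix
\section{Estimates for the stochastic wave equation}\label{app:est}

Let $\cX$ be the space of paths in $C([0,T];\Hh)$ whose first component lies in $L^4L^{12}$, and put
\[
 \bar\sH=\sup_{t\le T}\Vv(X_t)+\norm\omega_\infty^2\le\sH .
\]
We use two standard Strichartz estimates for $\Box=\partial_t^2-\Delta$ on $\R^{1+3}$; see \cite{Sog}. Writing $w[t]=(w,\partial_tw)(t)$, they read
\begin{align}
 \norm w_{L^4L^{12}}+\sup_t\norm{w[t]}_{\dot H^1\times L^2}&\le C\norm{w[0]}_{\dot H^1\times L^2}+C\norm{\Box w}_{L^1L^2},\label{eq:str1}\\
 \norm w_{L^4L^4}+\sup_t\norm{w[t]}_{\dot H^{1/2}\times\dot H^{-1/2}}&\le C\norm{w[0]}_{\dot H^{1/2}\times\dot H^{-1/2}}+C\norm{\Box w}_{L^{4/3}L^{4/3}}.\label{eq:str2}
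\end{align}
By finite speed of propagation and Gronwall's inequality, they hold on $[0,T]\times\T^3$ with inhomogeneous norms, also in the presence of the damping and mass terms. H\"older's inequality gives $\norm{u_1\cdots u_p}_{L^1L^2}\le C\prod\norm{u_i}_\cX$.

Hence \eqref{eq:shift} is locally well posed in $\cX$, and a solution continues as long as its norm is finite. By \eqref{eq:energy} and Gronwall's inequality, $\bar\sH$ is bounded in terms of $\Vv(\sx)$ and $\norm\omega_\infty$. For $p=3$, \eqref{eq:str1} gives
\begin{align}\label{eq:cubicS}
 \norm u_{L^4L^{12}}\le C\bar\sH^{3/2}.
\end{align}
For $p=5$ the corresponding bound is Corollary~\ref{cor:torus}. Solutions are therefore global.

\subsection{Subexponential amplification for the cubic equation}

\begin{proposition}\label{prop:cubic}
For $p=3$ and $0\le s\le t\le T$,
\[
 \log\norm{J_{s,t}}_{\mathcal L(\Hh)}\le C\bar\sH/\log(\e+\bar\sH).
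\]
\end{proposition}

\begin{proof}
By Gronwall's inequality we may assume that $\bar\sH$ is large.

\medskip\noindent\emph{Step 1. The Morawetz inequality.}
For every $x_0\in\T^3$,
\begin{align}\label{eq:mor3}
 \int_0^T\!\!\int_{|x-x_0|<1}\frac{u^4}{|x-x_0|}\,\dd x\,\dd t\le C\bar\sH .
\end{align}
By approximation, assume that the initial state is smooth. Put $r=|x-x_0|$ and $\mathcal N=\chi(r)(\partial_r+1/r)$, where $\chi\ge0$ is smooth, equals one for $r\le1$ and vanishes for $r\ge2$. Then
\[
 \frac{\dd}{\dd t}\ip{\bar v}{\mathcal Nu}=\ip{\Delta u-av-u^3}{\mathcal Nu}+\ip{\bar v}{\mathcal N\bar v}+\ip{\bar v}{\mathcal NB\omega}.
\]
The usual integrations by parts \cite{Mor} give
\[
 \ip{\Delta u}{\mathcal Nu}\le C\bar\sH,\qquad \ip{u^3}{\mathcal Nu}\ge\frac12\int\chi\frac{u^4}r-C\bar\sH,\qquad |\ip{\bar v}{\mathcal N\bar v}|\le C\bar\sH .
\]
The other terms, and $\ip{\bar v}{\mathcal Nu}$ itself, are $O(\bar\sH)$ by Hardy's inequality. This proves \eqref{eq:mor3}.

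\medskip\noindent\emph{Step 2. Potential energy along a chain.}
Take $\rho\asymp\bar\sH^{-1/2}$ and divide $[s,t]$ into $n\le T/\rho+1$ intervals $I_j$ of length at most $\rho$. A \emph{chain} is a sequence $x_0,\dots,x_{n-1}$ with $|x_{j+1}-x_j|\le C\rho$. Put $Q_j=I_j\times B(x_j,C\rho)$.

Extend the chain by repeating each endpoint $\lceil1/\rho\rceil$ times. On $Q_i$ we have $|x-x_j|\le C\rho(1+|i-j|)$, so
\[
 \rho\sum_j\frac{\one_{|x-x_j|<1}}{|x-x_j|}\ge c\log(1/\rho).
\]
Summing \eqref{eq:mor3} over the $O(1/\rho)$ centres $x_j$ therefore gives
\begin{align}\label{eq:tube}
 \sum_i\iint_{Q_i}u^4\le C\bar\sH/\log(1/\rho).
\end{align}

\medskip\noindent\emph{Step 3. Expansion over chains.}
Let $\mathbb H=H^{1/2}\times H^{-1/2}$. Consider \eqref{eq:lin} with $3u^2$ replaced by a potential $V$, on an interval of length at most one. By \eqref{eq:str2}, applied on subintervals where $\norm V_{L^2L^2}$ is small, its propagator has norm at most $\exp(C+C\norm V^2_{L^2L^2})$ on $\mathbb H$.

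Let $(\chi_x)$ be a smooth partition of unity at scale $\rho$, indexed by the points $x$ of a grid. Each $\chi_x$ acts on $\mathbb H$ with norm at most $C/\rho$. Let $J_j$ be the propagator over $I_j$. Then
\[
 J_{s,t}=\sum_{x_0,\dots,x_{n-1}}J_{n-1}\chi_{x_{n-1}}\cdots J_0\chi_{x_0}.
\]
By finite speed of propagation only chains contribute, and in $J_j\chi_{x_j}$ the potential may be replaced by $3u^2\one_{Q_j}$. There are at most $\rho^{-3}C^n$ chains. Hence \eqref{eq:tube} gives
\[
 \log\norm{J_{s,t}}_{\mathcal L(\mathbb H)}\le C\rho^{-1}\log(1/\rho)+C\bar\sH/\log(1/\rho)\le C\bar\sH/\log\bar\sH .
\]
Finally $\norm{u^2w}_{L^2}\le C\norm u_{L^{12}}^2\norm w_{H^{1/2}}$. By Duhamel's formula and \eqref{eq:cubicS}, passing from $\mathbb H$ to $\Hh$ costs only a factor $C\bar\sH^3$.
\end{proof}

\subsection{Spacetime norms for the quintic equation}
Consider $\Box u+u^5=g$ on $\R^{1+3}$, with energy and momentum densities
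\[
 e=\tfrac12(u_t^2+|\nabla u|^2)+\tfrac16u^6,\qquad \mathbf p=-u_t\nabla u .
\]
For $g=0$, finite energy data give a global solution whose $L^4L^{12}$ norm is bounded by a function of the energy; see \cite{BG} and \cite[Theorem~1.1]{Tao}. The standard perturbation argument, on finitely many intervals where $\norm g_{L^1L^2}$ is small, extends this to $g\in L^1L^2$. The bound then depends also on $\norm g_{L^1L^2}$. The solution depends continuously on the data and on $g$, and is smooth when they are.

For compactly supported $g$ we use the scale invariant quantity
\[
 [g]=\norm g_{L^2(\R^{4})}(\operatorname{diam}\operatorname{supp}g)^{1/2}\ge\norm g_{L^1L^2}.
\]

\begin{proposition}\label{prop:poly}
There are absolute constants $C,\beta_0$ with the following property. Let $M\ge1$, let $g$ be supported in $\{t\ge0\}$ with $[g]\le M^{-60}$, and let $u$ have energy at most $M$ at time zero. Then
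\[
 \norm u^8_{L^8L^8}+\norm u_{L^4L^{12}}^4\le CM^{\beta_0}.
\]
\end{proposition}

\begin{proof}
A \emph{wave of size $M\ge1$} is a solution with smooth compactly supported data and forcing, with $[g]\le M^{-60}$, whose energy before the support of $g$ is at most $M$. By approximation it suffices to treat such waves.

The energy of a wave is always at most $CM$. Its energy and momentum vary by at most $C[g]M^{1/2}$. Before the support of $g$ they are constant and transform as a four-vector. Let $\nu=u^8\,\dd t\,\dd x$ and $\Sigma=\nu(\R^4)$; the number $\Sigma$ is invariant under scaling and Lorentz transformations.

We have $\norm{u^5}_{L^1L^2}\le\norm u_{L^8L^8}^2\norm u_{L^4L^{12}}^3$. Applying \eqref{eq:str1} on $O(1+M^4\Sigma)$ intervals where $\norm u^2_{L^8L^8}\le c/M$ gives
\begin{align}\label{eq:412}
 \norm u^4_{L^4L^{12}}\le CM^6(1+\Sigma).
\end{align}
It therefore suffices to prove $\Sigma\le AM^\beta$ for some $A,\beta$. For $M\le M_0$ this holds with $A=A(M_0)\ge2$. We let $M>M_0$ and assume the bound for all sizes at most $M/2$. Constants $C$ do not depend on $A$, $\beta$ or $M_0$.

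\medskip\noindent\emph{Step 1. On most scales around a point, the wave moves radially.}
Take any point of spacetime as the origin, and write $z=(t,x)$ with Euclidean norm $|z|$. The Morawetz inequality \cite{Mor}, with multiplier $\partial_ru+u/r$, gives
\[
 \iint\Big(\frac{|x\times\nabla u|^2}{|x|^3}+\frac{u^6}{|x|}\Big)\le CM .
\]
Apply it also in the three frames with velocity $1/2$ along the axes. In frame $i$ the rotation $x_i\partial_j-x_j\partial_i$ becomes a constant multiple of $x_i\partial_j-x_j\partial_i-\frac12(t\partial_j+x_j\partial_t)$. Hence
\begin{align}\label{eq:mor5}
 \iint\Big(\frac{|t\nabla u+xu_t|^2}{|z|^3}+\frac{u^6}{|z|}\Big)\le CM .
\end{align}
Put $V(z)=2tx/|z|^2$, so that $|V|\le1$, and
\begin{align}\label{eq:q}
 \mathfrak q=e-V\cdot\mathbf p=\frac{|t\nabla u+xu_t|^2}{|z|^2}+\frac{t^2-|x|^2}{2|z|^2}(u_t^2-|\nabla u|^2)+\frac{u^6}6\ \ge\ \frac{u^6}6 .
\end{align}
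For $k\in\mathbb Z$ let $D_k=\{2^k\le|z|<2^{k+1}\}$ and
\[
 \sigma_k=M^{-1}\sup_t\int_{2^{k-1}\le|z|\le2^{k+2}}\mathfrak q\,\dd x .
\]
Let $\eps_k$ be the part of the integral \eqref{eq:mor5} over $2^{k-2}\le|z|\le2^{k+3}$. We claim that
\begin{align}\label{eq:sigma}
 \sigma_k\le C(\eps_k/M)^{1/6}+CM^{-30}.
\end{align}
By scaling let $k=0$. Let $\chi\ge0$ be smooth, equal to one on $\{1/2\le|z|\le4\}$ and supported in $\{1/4\le|z|\le8\}$. Put $I(t)=\int\chi\mathfrak q\,\dd x$. For a test function $\psi$,
\[
 \iint\psi(u_t^2-|\nabla u|^2)=\iint\big(\psi(u^6-gu)+\tfrac12u^2\Box\psi\big).
\]
With \eqref{eq:q} and H\"older's inequality, this gives $\int I\,\dd t\le C(\eps_0+\eps_0^{1/3}+[g]M^{1/2})$. The local conservation laws for $e$ and $\mathbf p$ give $|I(t)-I(t')|\le CM|t-t'|+C[g]M^{1/2}$. Since $I\ge0$, it follows that $\sup I\le C(M\int I)^{1/2}+C[g]M^{1/2}$, which proves \eqref{eq:sigma}.

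As $\sum\eps_k\le CM$, for large $M_0$ we obtain
\begin{align}\label{eq:count}
 \#\{k:\sigma_k>s\}\le Cs^{-6},\qquad s\ge M^{-25}.
\end{align}

\medskip\noindent\emph{Step 2. Annuli with $\sigma_k\le M^{-25}$.}
Let $D_k(t)$ be the time slice of $D_k$. On these annuli $\norm u^2_{L^6(D_k(t))}\le CM^{-8}$. Apart from at most two values of $k$, a nonempty slice lies in $\{2^{k-1}\le|x|\le2^{k+1}\}$. So the inequalities of Sobolev and Hardy give $\sum_k\norm u_{L^6(D_k(t))}^2\le CM$. Since $\int_{D_k(t)}u^8\le\norm u^4_{L^6(D_k(t))}\norm u^4_{L^{12}}$, estimate \eqref{eq:412} yields
\begin{align}\label{eq:quiet}
 \sum_{\sigma_k\le M^{-25}}\nu(D_k)\le CM^{-1}(1+\Sigma).
\end{align}

\medskip\noindent\emph{Step 3. Lowering the energy by a boost.}
Suppose $\sigma_k\le\delta^6$ with $M^{-1}\le\delta\le\delta_0$, where $\delta_0\le1/4$ is a small constant. Scale to $k=0$ and cover $D_0$ by $O(\delta^{-8})$ sets
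\[
 Q=\{|t-t_1|\le\delta^2,\ |x-x_1|\le\delta^2\},\qquad z_1=(t_1,x_1)\in D_0 .
\]
Let $\chi_1$ be a cutoff equal to one on $B(x_1,2\delta^2)$ and supported in $B_1=B(x_1,3\delta^2)$. Let $\tilde u$ be the solution with the same $g$ and data $\chi_1u[t_1]$. Then $\tilde u=u$ on $Q$.

At time $t_1$,
\[
 \int|u\nabla\chi_1|^2\le C\Big(\int_{B_1}u^6\Big)^{1/3}\le C\delta^2M ,
\]
and $|V-V(z_1)|\le C\delta^2$ on $B_1$. The density $e-V(z_1)\cdot\mathbf p$ is the sum of $u^6/6$ and a nonnegative quadratic form in $(u_t,\nabla u)$. So the energy $\tilde E$ and momentum $\tilde P$ of $\tilde u$ satisfy
\[
 \tilde E\le CM,\qquad \tilde E-|\tilde P|\le\tilde E-V(z_1)\cdot\tilde P\le C\delta^2M .
\]
The outer bounds persist before the support of $g$, because $[g]M^{1/2}\le\delta^2M$.

Now boost along $\tilde P$ with rapidity $\log(1/\delta)$. The energy becomes
\[
 \tfrac12\big[\delta(\tilde E+|\tilde P|)+\delta^{-1}(\tilde E-|\tilde P|)\big]\le C_1\delta M,
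\]
with an absolute constant $C_1\ge1$, while $[g]$ grows by a factor at most $\delta^{-1/2}$. Fix $\delta_0$ with $C_1\delta_0\le1/2$ and $C_1^{60}\delta_0^{59}\le1$. The boosted solution is then a wave of size $C_1\delta M\le M/2$. By induction,
\[
 \nu(D_k)\le C\delta^{-8}A(C_1\delta M)^\beta .
\]
For $M^{-25}<\sigma_k\le\delta_0^6$, use the smallest $\delta\in\{2^{-j}\delta_0:j\ge0\}$ with $\delta\ge\max\{\sigma_k^{1/6},M^{-1}\}$. Then $\sigma_k>(\delta/2)^{25}$. By \eqref{eq:count}, each value of $\delta$ is used at most $C\delta^{-150}$ times. For $\beta\ge159$ we conclude that
\begin{align}\label{eq:medium}
 \sum_{M^{-25}<\sigma_k\le\delta_0^6}\nu(D_k)\le C2^{-\beta}AM^\beta .
\end{align}

\medskip\noindent\emph{Step 4. The remaining annuli.}
For each centre $z$, let $N(z)$ be the union of the annuli around $z$ with $\sigma_k\le\delta_0^6$. By \eqref{eq:count}, it omits at most $L$ annuli, where $L$ is absolute. By \eqref{eq:quiet} and \eqref{eq:medium},
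\[
 \nu(N(z))\le\Theta:=CM^{-1}(1+\Sigma)+C2^{-\beta}AM^\beta .
\]
There is $n=n(L)$ such that any $n$ distinct points contain a pair $z_i\ne z_j$ with $z_j\in N(z_i)$. Indeed, a set of diameter $d$ splits into boundedly many subsets of diameter at most $d/8$. For large $n$, keeping the largest piece gives nested sets $F_0\supset\dots\supset F_L$, each with at least two points. Take $z_i\in F_L$. Each $F_l$ contains a point whose distance from $z_i$ lies between $\frac12\operatorname{diam}F_l$ and $\operatorname{diam}F_l$. These points lie in $L+1$ different annuli around $z_i$.

Integrating against $\nu^{\otimes n}$ gives $\Sigma^n\le n^2\Theta\,\Sigma^{n-1}$, that is, $\Sigma\le n^2\Theta$. For large $\beta$ and $M_0$ this reads $\Sigma\le\frac12(1+\Sigma)+\frac14AM^\beta$. Hence $\Sigma\le AM^\beta$, which closes the induction.
\end{proof}

\begin{corollary}\label{cor:torus}
For $p=5$ there is an absolute constant $\beta_1\ge1$ such that $\int_0^T\norm u^4_{L^{12}}\,\dd t\le C\bar\sH^{\beta_1}$.
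\end{corollary}

\begin{proof}
Let $I=[t_0,t_0+\tau]$ with $\tau\le1/\bar\sH$. Put $\zeta=\int_{t_0}^tB\omega\,\dd s$ and $y=u-\zeta$. Then
\[
 \Box y+y^5=g:=\Delta\zeta-av+y^5-(y+\zeta)^5,
\]
and on $I\times\T^3$,
\[
 \norm g_{L^2L^2}\le C\tau^{1/2}\bar\sH^{1/2}+C\tau\bar\sH^{1/2}\big(1+\norm y^4_{L^8L^8}\big).
\]
Lift to $\R^3$, and cut off $y[t_0]$ and $g$ outside a fixed ball containing the unit neighbourhood of a period cube. By finite speed of propagation, Proposition~\ref{prop:poly} applies to $y$ with $M=C\bar\sH$ as long as $\norm g_{L^2L^2}\le cM^{-60}$. For $\tau=c'\bar\sH^{-\beta_0-122}$, a continuity argument shows that this holds on all of $I$. Summing over $O(1/\tau)$ intervals proves the claim.
\end{proof}

\subsection{Dependence on the data and Lyapunov structure}

\begin{lemma}\label{lem:dep}
The map $(\sx,\omega)\mapsto X\in\cX$ is continuous. For a large constant $C_0$, Assumption~\ref{as:amp} holds with
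\[
 \Xi=\frac{C_0\bar\sH}{\log(\e+\bar\sH)},\quad\theta=1\quad(p=3),\qquad\quad \Xi=C_0\bar\sH^{\beta_1},\quad\theta=\frac1{\beta_1+1}\quad(p=5).
\]
Its first inequality remains true with $\norm h_\infty$ in place of $\norm h_{H_T}$, for any $h\in E$. Moreover, on bounded subsets of $\Hh\times E$,
\begin{align}\label{eq:weak}
 \sup_{t\le T}\norm{\Phi_t(\sx,\omega)-\Phi_t(\sy,\omega')}_{\Hh^{-1}}\le C\big(\norm{\sx-\sy}_{\Hh^{-1}}+\norm{\omega-\omega'}_\infty\big).
\end{align}
\end{lemma}

\begin{proof}
For large $C_0$, both $\norm{J_{s,t}}$ and any fixed polynomial in $\bar\sH$ are at most $\e^{\Xi/20}$. For $p=3$ this follows from Proposition~\ref{prop:cubic}. For $p=5$ it follows from Gronwall's inequality, the bound $\norm{u^4w}_{L^2}\le C\norm u_{L^{12}}^4\norm w_{H^1}$ and Corollary~\ref{cor:torus}. By Duhamel's formula and \eqref{eq:str1}, the solution of \eqref{eq:lin} with a source in $L^1\Hh$ is therefore bounded in $\cX$ by $\e^{\Xi/10}$ times the norms of its data and source.

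The difference $w$ of the solutions of \eqref{eq:shift} for $(\sx+\xi,\omega+h)$ and $(\sx,\omega)$ solves this linear equation with data $\xi$ and source $(Bh,-aBh-N)$. As long as $\norm w_\cX\le1$,
\[
 \norm N_{L^1L^2}\le C(1+\norm u_\cX)^{p-2}\norm w_\cX^2\le\e^{\Xi/20}\norm w^2_\cX .
\]
Let $\delta=\norm\xi+\norm h_\infty\le\e^{-\Xi/2}$. A continuity argument gives $\norm w_\cX\le C\e^{\Xi/10}\delta$, and shows that $w$ is within $\e^{\Xi/2}\delta^2$ of the solution with $N=0$. Since $\norm h_\infty\le\sqrt T\norm h_{H_T}$, both inequalities follow for large $C_0$, as does continuity in $\cX$. The operators $J$ and $\cA$ depend continuously on $u^{p-1}\in L^1L^3$, so they and $\Xi$ are continuous.

Finally, the difference of two solutions solves a linear equation whose potential $V$ is bounded in $L^1L^3$. Since $\norm{Vw}_{H^{-1}}\le C\norm V_{L^3}\norm w_{L^2}$, Gronwall's inequality in $\Hh^{-1}$ gives \eqref{eq:weak}.
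\end{proof}

\begin{lemma}\label{lem:lyap}
There is $\kappa>0$ such that Assumptions~\ref{as:lyap} and~\ref{as:acc} hold whenever $\e^{-\kappa T}\le1/16$.
\end{lemma}

\begin{proof}
By \eqref{eq:coercive}, $\mathsf V\ge2\kappa\Vv-C$ for some $\kappa>0$. It\^o's formula gives
\[
 \dd\Vv=\Big(\tfrac12\sum_j\norm{b_j}^2_{L^2}-\mathsf V\Big)\dd t+\dd\mathsf M,\qquad \dd\langle\mathsf M\rangle\le C\Vv\,\dd t .
\]
With $\mathsf N_t=\int_0^t\e^{\kappa s}\dd\mathsf M_s$, this implies $\e^{\kappa t}\Vv(X_t)\le\Vv(\sx)+C+\mathsf N_t-c\langle\mathsf N\rangle_t$ on $[0,T]$. By the exponential martingale inequality and Fernique's theorem,
\[
 Z=\sup_{t\le T}\big(\Vv(X_t)-\e^{-\kappa t}\Vv(\sx)\big)_++\norm\omega^2_{C^{1/4}}
\]
has an exponential tail, uniformly in $\sx$.

With zero driver, $\frac{\dd}{\dd t}\Vv=-\mathsf V$. By \eqref{eq:coercive}, solutions then tend to zero uniformly on $\{\Vv\le R\}$. By Lemma~\ref{lem:dep}, on a fixed number of blocks all sufficiently small drivers keep the solutions uniformly close to these. Such drivers have positive measure.
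\end{proof}

\section{Two probabilistic lemmas}

The first lemma is a form of the argument in \cite{MP}; the affine case is \cite[Lemma~B.1]{LL}.

\begin{lemma}\label{lem:sep}
There is a Borel set $\Omega_*\subset E$ of full measure with the following property. If $\omega\in\Omega_*$, if $P(t,y)$ is a polynomial in $y$ with coefficients in $C^1[0,T]$, and if $P(t,\omega(t))\equiv0$, then $P\equiv0$.
\end{lemma}

\begin{proof}
By L\'evy's theorem, for almost every $\omega$ the measures $\sum_i\Delta_i\omega^j\Delta_i\omega^k\delta_{t_i}$ along the dyadic partitions converge weakly to $\delta_{jk}\,\dd t$. Let $\Omega_*$ be the set of these paths. By Taylor's formula, the quadratic variation of $P(t,\omega(t))$ is then $\int_0^T|\nabla_yP(t,\omega(t))|^2\dd t$. So every $\partial_{y_j}P$ vanishes along $\omega$. By induction on the degree $\nabla_yP\equiv0$, and hence $P\equiv0$.
\end{proof}

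\begin{lemma}\label{lem:tail}
Let $0<\theta\le1$. Suppose that $\zeta_k\ge-1$ and that, conditionally on $\zeta_0,\dots,\zeta_{k-1}$, the variable $\zeta_k$ has mean at most $-1/4$ and tail at most $C\e^{-cr^\theta}$. Then
\[
 \Prob\Big\{\sup_n\sum_{k<n}\zeta_k>s\Big\}\le C'\e^{-c's^\theta},\qquad s\ge0 .
\]
\end{lemma}

\begin{proof}
Fix $n\ge1$ and put $l=n+s$, $\tilde\zeta_k=\min\{\zeta_k,l\}$ and $t=c_1l^{\theta-1}$. Then $t\tilde\zeta_k^+\le c_1(\zeta_k^+)^\theta$. For small $c_1$, the conditional mean of $\e^{t\tilde\zeta_k}$ is therefore at most $1-t/4+Ct^2\le\e^{-t/8}$. Hence
\[
 \Prob\Big\{\sum_{k<n}\zeta_k>s\Big\}\le Cn\e^{-cl^\theta}+\e^{-t(s+n/8)}\le Cn\e^{-c''(n+s)^\theta}.
\]
Summation over $n$ completes the proof.
\end{proof}

\end{document}
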